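# The Landau equation from the weak-coupling limit with vanishing noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N=\varepsilon^{-3}$ particles on the three-dimensional torus, interacting through the potential $\sqrt\varepsilon\,\Phi(x/\varepsilon)$. The velocities obey Newton's law exactly. The positions are perturbed by independent noises whose intensity vanishes like a power of $\varepsilon$, both macroscopically and on the scale of one collision. We prove that the empirical measure converges, with a rate, to the solution of the nonlinear inhomogeneous Landau equation, on every time interval on which that solution is smooth and rapidly decaying. No hierarchy is truncated, and the data need not be close to equilibrium. For Cauchy noise, every smooth radial potential of finite range is allowed. For Brownian noise we assume $\int\Phi=0$ and the absence of vacuum.

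## 1. Introduction

Let $\Phi\in C_c^\infty(\mathbb R^3)$ be radial, nonzero and supported in the unit ball. In the weak-coupling limit, $N=\varepsilon^{-3}$ particles interact through $\sqrt\varepsilon\,\Phi(x/\varepsilon)$. Since Bogolyubov, their distribution has been expected to follow the Landau equation

$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q(g,h)=(a*g):\nabla_v^2h-(\partial_{\alpha\beta}a_{\alpha\beta}*g)\,h. \tag{1}$$

The convolutions are in $v$, and

$$a(w)=\frac A{|w|}\Big(I-\frac{w\otimes w}{|w|^2}\Big),\qquad A=\frac1{8\pi}\int_0^\infty\rho^3\hat\Phi(\rho)^2\,d\rho .$$

### Previous results

Bobylev, Pulvirenti and Saffirio [1] proved that the first iterate of a reformulated BBGKY hierarchy converges to the first iterate of (1). The other closest results are the following.

- Velázquez and Winter [2] and Winter [3] obtain nonlinear Landau equations from truncations of the hierarchy.
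- In the related mean-field scaling, Duerinckx and Saint-Raymond [4] and Duerinckx [5] obtain the collisional correction on times much shorter than the kinetic time. Duerinckx and Le Bihan [6] reach the kinetic time for a truncated linear hierarchy, in high dimension and with added velocity noise.
- Linear equations have been derived for one particle in a fixed random medium [7, 8]. Bodineau and Le Bris [9] treat a tagged particle in an ideal gas in dimension $d\ge4$.
- At low density, linear and linearized Landau equations are derived in [10, 11]. The long-time derivations of the Boltzmann equation [12, 13] also concern low density, whereas here each particle undergoes about $\varepsilon^{-1}$ collisions.
- For Kac-type particle approximations, such as [14], the Landau diffusion is part of the definition of the model.

To our knowledge, (1) has not been derived on any macroscopic time interval from the pair forces of the full $N$-body system in this scaling, with or without a vanishing noise.

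### The result

We add a vanishing noise, as Olla, Varadhan and Yau [15] did for the Euler equations. Let $F=-\nabla\Phi$, and let $F_\varepsilon$ be the periodization of $F(\cdot/\varepsilon)$ on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. The particles $z_i=(x_i,v_i)$, $1\le i\le N=\varepsilon^{-3}$, solve

$$dx_i=v_i\,dt+dL_i,\qquad \dot v_i=\varepsilon^{-1/2}E_i,\qquad E_i=\sum_{j\ne i}F_\varepsilon(x_i-x_j). \tag{2}$$

The $L_i$ are independent Brownian motions or Cauchy processes, with generator

$$\text{(B)}\quad \mathcal N=\eta\varepsilon\Delta_x\qquad\text{or}\qquad\text{(C)}\quad\mathcal N=-\eta(-\Delta_x)^{1/2}.$$

In the microscopic variables $(t/\varepsilon,x/\varepsilon)$ these generators are $\eta\Delta$ and $-\eta(-\Delta)^{1/2}$. Thus $\eta$ measures the noise during one collision.

Write $\mu_t=N^{-1}\sum_i\delta_{z_i(t)}$, and let $d_{\rm BL}$ be the bounded Lipschitz distance. Let $\mathcal S$ be the space of smooth functions on $\mathbb T^3\times\mathbb R^3$ all of whose derivatives decay rapidly in $v$.

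**Theorem.** *There is an absolute constant $\gamma_0>0$ with the following property. Let $T<\infty$, and let $f\in C([0,T];\mathcal S)$ be a nonnegative solution of (1) of mass one. Let the $z_i(0)$ be independent with law $f_0$, and independent of the noise. Let $\eta=\varepsilon^\gamma$ with $0<\gamma\le\gamma_0$. In case (B), assume also that $\int\Phi=0$ and that $\int f\,dv>0$ on $[0,T]\times\mathbb T^3$.*

*Then there is a constant $C$ such that, for every $D$ and all sufficiently small $\varepsilon$,*

$$\mathbb P\Big(\sup_{t\le T}d_{\rm BL}(\mu_t,f_t)\le C\varepsilon^\gamma\Big)\ge1-\varepsilon^D .$$

*In particular, each $j$-particle marginal converges weakly to $f_t^{\otimes j}$, uniformly on $[0,T]$.*

No noise acts on the velocities. The whole collision operator comes from the Newtonian forces, and $A$ is the constant predicted in [1]. In case (B), the typical displacement caused by the noise over all of $[0,T]$ is $o(\sqrt\varepsilon)$. The theorem applies for every $T$ to the global homogeneous solutions of Guillen and Silvestre [16], started at any positive time.

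We do not treat $\eta=0$, which remains open. The exponent $\gamma_0$ is small and is not optimized.

### Method

The force has size $\varepsilon^{-1/2}$. In Section 3 we remove it with a corrector, following the perturbed test function method [17], and average the remaining two- and three-body terms. This gives a closed equation as long as no region is overcrowded.

To exclude overcrowding we need stability uniformly in $x$, down to mesoscopic scales. For Cauchy noise this follows from an energy estimate (Section 4). Brownian noise is too weak at those scales. In Section 5 we use instead the smoothing of the Landau diffusion itself, together with an $L^p$ contraction based on velocity averaging [18].

Both arguments lose powers of $\eta$. We therefore compare the particles with an approximate solution of high order, as in Caflisch's fluid limit [19].

## 2. Preliminaries

### 2.1 Conventions

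Set

$$\lambda=\varepsilon^{1/2},\qquad\tau=\varepsilon^{5/6},\qquad\zeta=\varepsilon^{1/12},\qquad K=\eta^{-1/4}.$$

We write $X\lesssim Y$ if $|X|\le CY$ with $C$ independent of $\varepsilon$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $X\lesssim\eta^{-C}Y$ with an *absolute* exponent $C$. Thus $K\prec1$ and $\log(1/\varepsilon)\prec1$. Only finitely many such exponents occur. We choose $\gamma_0$ last, so that these factors are negligible against the fixed powers of $\varepsilon$ that appear.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\varepsilon^D)$ for every $D$.

Fix a smooth cutoff $\chi(v)=\chi_0(v/K)\in[0,1]$, equal to $1$ for $|v|\le2K$ and to $0$ for $|v|\ge3K$. Let $\|\cdot\|_{-m}$ be the norm dual to $C_b^m(\mathbb R_v^3)$, so that $\|\cdot\|_0$ is total variation. Mollifying the test function gives

$$\|h\|_{-1}\lesssim\|h\|_0^{1-1/m}\|h\|_{-m}^{1/m}. \tag{3}$$

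Let $P_r(x)=\pi^{-2}r(r^2+|x|^2)^{-2}$ be the Poisson kernel, periodized when its argument is a position. We use freely that

$$P_r*P_{r'}=P_{r+r'},\qquad|\nabla^bP_r|\lesssim r^{-b}P_r,\qquad P_r(x+h)\lesssim(1+|h|/r)^4P_r(x),$$

and that $P_{r'}\le(r/r'+r'/r)^3P_r$.

Let $\nu_t$ be the density of $L_i(t)$, and let $S_th(x,v)=(\nu_t*_xh)(x-tv,v)$ be the free semigroup. Our main object is

$$g_s=S_\tau\,\mu_{(s-\tau)_+},$$

a smooth function of $x$ with values in the nonnegative measures in $v$.

For a time lag $\sigma\ge0$, define

$$r(\sigma)=\begin{cases}\varepsilon+\sqrt{\eta\varepsilon\sigma}+\sigma^{3/2}&\text{(B)},\\ \varepsilon+\eta\sigma&\text{(C)},\end{cases}\qquad\beta=1+\frac\sigma r,\qquad\Lambda=\beta^2+\frac{\lambda\beta}r .$$

On bounded intervals of $\sigma$, direct computation gives

$$\beta\prec\varepsilon^{-1/4},\quad\Lambda\prec\varepsilon^{-1/2},\quad\int\Lambda\,d\sigma\prec1,\quad\int\frac{d\sigma}r\prec\varepsilon^{-1/4},\quad\frac\varepsilon{r(\tau)}\prec\zeta. \tag{4}$$

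Moreover $\nu_\tau+r(\tau)|\nabla\nu_\tau|\lesssim P_{r(\tau)}$ and $r(\sigma)+r(\tau)\asymp r(\sigma+\tau)$.

### 2.2 Tame configurations

A configuration with empirical measure $\mu$ is *$K'$-tame* if all $|v_j|\le K$ and

$$\mu\{|x+\sigma v-y|<r(\sigma)\}\le K'r(\sigma)^3\qquad(0\le\sigma\le1,\ y\in\mathbb T^3). \tag{5}$$

*Tame* means $K$-tame. By Chernoff's bound and a union bound, the initial configuration is tame w.o.p., and we work on that event.

Let $T_*$ be the minimum of $T$ and the exit time from the tame set. That set is closed, and at most one particle jumps at a time. So the configuration is $2K$-tame on all of $[0,T_*]$.

Covering the torus by balls shows that every $K^2$-tame configuration satisfies, for all $y$ and all bounded $\sigma$,

$$|E_i|\prec1,\qquad\langle\mu,P_{r(\sigma)}(x+\sigma v-y)\rangle\prec1. \tag{6}$$

Using the lag $\sigma+\tau$, the second bound also holds for $g_s$ when $s\le T_*+\tau$. For $\sigma\le1$ it holds for $g_s$ in the sharper form $\lesssim K$. Likewise $\sup_x\|g_s(x)\|_0\prec1$.

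### 2.3 The regularized equation

Let $\iota=2$ in case (B) and $\iota=1$ in case (C), and define

$$a_\eta(w)=\int\frac{k\otimes k\;\hat\Phi(k)^2}{2\eta|k|^\iota-ik\cdot w}\,\frac{dk}{(2\pi)^3}.$$

The matrix $a$ is the same integral with $\pi\delta(k\cdot w)$ in place of the reciprocal of the denominator. The one-dimensional marginals of $P_r$ are Cauchy densities. Integrating over each sphere $|k|=\rho$ therefore gives $a_\eta=\pi_\eta*a$. Here $\pi_\eta$ is the average of $P_{2\eta\rho^{\iota-1}}$ over the probability measure proportional to $\rho^3\hat\Phi(\rho)^2d\rho$. Hence

$$a_\eta\ge0,\qquad|a_\eta(w)|\lesssim|w|^{-1},\qquad\partial_{\alpha\beta}(a_\eta)_{\alpha\beta}=-8\pi A\,\pi_\eta .$$

The Fourier formula gives $\|a_\eta\|_{C^3}\prec1$; in case (B) we use $\hat\Phi(k)=O(|k|^2)$. In case (C), $|\nabla^ba_\eta|\lesssim\eta^{-b}|w|^{-1}$ for every $b$.

Let $Q_\eta$ be $Q$ with $a_\eta$ in place of $a$. Then $\langle Q_\eta(g,h),\psi\rangle=\langle h,\mathcal A[g]\psi\rangle$, where

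$$\mathcal A[g]=(a_\eta*g):\nabla_v^2+2(\operatorname{div}a_\eta*g)\cdot\nabla_v .$$

Since $\|P_r*G-G\|_\infty\lesssim r\|G\|_{C^2}$, we have $Q_\eta-Q=O(\eta)$ as bilinear maps on $\mathcal S$.

**Lemma 1.** *Let $B=\nabla\cdot(\mathbf a\nabla)+\mathbf b\cdot\nabla+\mathbf c$ on $\mathbb R^3$ or $\mathbb T^3\times\mathbb R^3$, with $\mathbf a\ge0$ symmetric and all coefficients $O(1)$ in $C^{10n}$. Let $J=(1-h^2\Delta)^n$ with $0<h\le1$. Then $\langle J^{\pm1}BJ^{\mp1}w,w\rangle\le C\|w\|_2^2$, uniformly in $h$.*

*Proof.* Write all operators as polynomials in $h\partial$. A commutator with $J$ gains a factor $h$ and raises the degree by at most $2n-1$. So conjugating $\mathbf b\cdot\nabla+\mathbf c$ changes it by a bounded operator, and integration by parts handles this part.

For the symmetric operator $B_0=\nabla\cdot(\mathbf a\nabla)\le0$,

$$\langle J^{\pm1}B_0J^{\mp1}w,w\rangle=\langle B_0w,w\rangle+\tfrac12\langle J^{-1}[J,[J,B_0]]J^{-1}w,w\rangle .$$

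The double commutator has degree at most $4n$ and coefficients $O(1)$ in $C^{2n}$. So the last term is $O(\|w\|_2^2)$. ∎

**Lemma 2.** *There is $f^\eta=f+O(\eta)$ with $f_0^\eta=f_0$ and*

$$\operatorname{Res}(f^\eta):=(\partial_t+v\cdot\nabla_x-\mathcal N)f^\eta-Q_\eta(f^\eta,f^\eta)=O(\varepsilon),$$

*both bounds holding in $C([0,T];\mathcal S)$.*

*Proof.* Let $\mathcal Le=(\partial_t+v\cdot\nabla_x)e-Q(f,e)-Q(e,f)$. For $q\ge1$ we have an energy estimate for $\mathcal L$ in each norm $\|(1-\Delta_{x,v})^n\langle v\rangle^qe\|_2$. Indeed:

- Lemma 1 applies to $\langle v\rangle^qQ(f,\langle v\rangle^{-q}\,\cdot)$.
- The commutator with $v\cdot\nabla_x$ has constant coefficients and order $2n$.
- The map $e\mapsto Q(e,f)$ is bounded, because $\|a*e\|_{L_v^\infty}\lesssim\|\langle v\rangle e\|_{L_v^2}$.

By vanishing viscosity, $\mathcal L$ with zero initial data has a continuous inverse on $C([0,T];\mathcal S)$.

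Set $f^{(0)}=f$, $e_k=-\mathcal L^{-1}\operatorname{Res}(f^{(k)})$ and $f^{(k+1)}=f^{(k)}+e_k$. Then

$$\begin{aligned}\operatorname{Res}(f^{(k+1)})={}&-\mathcal Ne_k-Q_\eta(e_k,e_k)+[Q(f,e_k)-Q_\eta(f^{(k)},e_k)]\\&+[Q(e_k,f)-Q_\eta(e_k,f^{(k)})].\end{aligned}$$

By induction, $f^{(k)}-f=O(\eta)$ and $\operatorname{Res}(f^{(k)})=O(\eta^{k+1})$. Stop at some $k\ge1/\gamma$. ∎

## 3. A closed equation for the empirical measure

### 3.1 The corrector

Let $s_1=\lambda$ in case (B) and $s_1=1$ in case (C). Define

$$u(x,w)=\frac1\varepsilon\int_0^{s_1}(\nu_{2s}*F_\varepsilon)(x+sw)\,ds,\qquad R(x,w)=(\nu_{2s_1}*F_\varepsilon)(x+s_1w).$$

Then $(w\cdot\nabla_x+2\mathcal N)u=\varepsilon^{-1}(R-F_\varepsilon)$. We bound $u$ by the even function

$$M(x,w)=\varepsilon^3\int_0^{s_1}P_{r(s)}(x+sw)\,\frac{ds}{\varepsilon+s}.$$

**Lemma 3.** *For $b\le2$ and $d\le1$,*

$$|(\varepsilon\nabla_x)^b\nabla_w^du|\prec M,\qquad|\nabla_w^2u|\prec\varepsilon^{-1/4}M. \tag{7}$$

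*For every $K^2$-tame configuration and every $z$,*

$$\sum_jM(z-z_j)\prec1,\qquad\sum_j|R(z-z_j)|\prec\varepsilon^{3/4}. \tag{8}$$

*Finally, in $C^1(|w|\le2K)$,*

$$\varepsilon^{-3}\int F_\varepsilon(x)\otimes u(x,w)\,dx=a_\eta(w)+O_\prec(\lambda). \tag{9}$$

*Proof.* The moments of $F$ of order less than $n$ vanish, where $n=1$ in case (C) and $n=3$ in case (B). The latter uses $\int\Phi=0$. Hence, for $s\le s_1$ and $r=r(s)$,

$$|\nabla^b(\nu_{2s}*F_\varepsilon)|\prec\varepsilon^3(\varepsilon/r)^nr^{-b}P_r .$$

To see this, put the derivatives on $F_\varepsilon$ if the width of $\nu_{2s}$ is less than $\varepsilon$. Otherwise put them on $\nu_{2s}$, and Taylor expand it over the support of $F_\varepsilon$.

In both cases $\varepsilon^{-1}(\varepsilon/r)^n\beta(s)\prec(\varepsilon+s)^{-1}$, and each $w$-derivative costs at most $\beta(s)$. This proves (7). The bounds (8) follow from (6) and $(\varepsilon/r(s_1))^n\prec\varepsilon^{3/4}$.

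For $|x|\le\varepsilon$ and $|w|\le2K$, the same estimate on $\mathbb R^3$ shows that the nonzero periodic images contribute $O_\prec(\varepsilon^3)$ to $u$ and $\nabla_wu$. Without these images, the left side of (9) equals, by Plancherel's theorem,

$$\int_0^{s_1/\varepsilon}ds\int k\otimes k\;\hat\Phi(k)^2e^{-s(2\eta|k|^\iota-ik\cdot w)}\frac{dk}{(2\pi)^3}.$$

The inner integral and its $w$-gradient are $\prec s^{-2}$ for $s\ge1$. Extending the $s$-integral to infinity gives (9). ∎

### 3.2 The averaged equation

Fix $t\in[\tau,T+2]$ and $y\in\mathbb T^3$. For $0\le s\le t-\tau$, put $\sigma=t-s$ and evaluate $r,\beta,\Lambda$ at $\sigma$. Let

$$W_s(x,v)=P_r(x+\sigma v-y),\qquad\mathcal D=\partial_s+v\cdot\nabla_x+\mathcal N .$$

A deterministic function $\psi_s(x,v)$ is *admissible* if

$$|\nabla_x^b\nabla_v^d\psi|\prec r^{-b}\beta^dW\quad(b+d\le3),\qquad|\nabla_x^b\nabla_v^d\mathcal D\psi|\prec r^{-b}\beta^{d+2}W\quad(b+d\le1).$$

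**Proposition 4.** *If $\psi$ is admissible, then w.o.p., for all $t'\le T_*\wedge(t-\tau)$,*

$$\langle\mu_{t'},\psi_{t'}\rangle=\langle f_0,\psi_0\rangle+\int_0^{t'}\langle g_s,(\mathcal D+\mathcal A[g_s])\psi_s\rangle\,ds+O_\prec(\zeta). \tag{10}$$

*Proof.* **Step 1: removing the large force.** Write $u_{ij}=u(z_i-z_j)$ and $R_{ij}=R(z_i-z_j)$. Set

$$U_i=\sum_{j\ne i}u_{ij},\qquad\Psi_i=\psi(z_i)+\lambda U_i\cdot\nabla_v\psi(z_i).$$

By the equation for $u$, the term $\lambda^{-1}E_i\cdot\nabla_v\psi$ cancels in Itô's formula. The drift of $\Psi_i$ is $X_i+Y_i$, where

$$\begin{aligned}X_i&=\mathcal D\psi+(E_i\otimes U_i):\nabla_v^2\psi+\sum_{j\ne i}\big[((E_i-E_j)\cdot\nabla_w)u_{ij}\big]\cdot\nabla_v\psi+\Gamma_i,\\Y_i&=\lambda U_i\cdot(\nabla_v\mathcal D\psi-\nabla_x\psi)+\lambda^{-1}\sum_{j\ne i}R_{ij}\cdot\nabla_v\psi .\end{aligned}$$

Here $\psi$ is evaluated at $z_i$, and $\Gamma_i$ is the cross-variation rate of $\lambda U_i$ and $\nabla_v\psi(z_i)$.

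In case (B),

$$\Gamma_i=2\eta\lambda\sum_{j\ne i}(\varepsilon\nabla_xu_{ij}):\nabla_x\nabla_v\psi .$$

In case (C) the Lévy measure is $\eta\pi^{-2}|h|^{-4}dh$, so (6)–(8) give

$$\frac1N\sum_i|\Gamma_i|\prec\lambda\int\Big(1\wedge\frac{|h|}\varepsilon\Big)\Big(1\wedge\frac{|h|}r\Big)\frac{dh}{|h|^4}\prec\frac\lambda r .$$

In case (C) we therefore move $\Gamma_i$ from $X_i$ to $Y_i$.

In both cases, on $K^2$-tame configurations,

$$X_i\prec\Lambda W(z_i),\qquad\frac1N\sum_i|Y_i|\prec\lambda\beta^3+\frac\lambda r+\varepsilon^{1/4}\beta .$$

By (4), the time integral of the last expression is $\prec\varepsilon^{1/4}$. Also $N^{-1}\sum_i\Psi_i=\langle\mu,\psi\rangle+O_\prec(\varepsilon^{1/4})$.

**Step 2: the martingale.** As a function of $x_j=x$, the sum $\sum_i\Psi_i$ equals a constant plus $\psi(x,v_j)+\lambda H_j(x)$, where

$$|H_j|+\varepsilon|\nabla H_j|\prec\beta\,\widetilde W(x,v_j),\qquad\widetilde W(z)=W(z)+\sum_iM(z_i-z)W(z_i).$$

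By (6) and (8), $\widetilde W\prec r^{-3}$, and $N^{-1}\sum_j\widetilde W(x_j+h,v_j)\prec1$ for every $h$.

Consider the martingale part of $N^{-1}\sum_i\Psi_i$. In case (B), its quadratic variation grows at a rate $\prec N^{-1}r^{-3}(\varepsilon r^{-2}+\beta^2)$. In case (C), the predictable rate is

$$\prec\frac1{Nr^3}\int\Big[\Big(1\wedge\frac{|h|}r\Big)^2+\varepsilon\beta^2\Big(1\wedge\frac{|h|}\varepsilon\Big)^2\Big]\frac{dh}{|h|^4}.$$

Both rates are $\prec N^{-1}r^{-3}(\sigma^{-1}+\beta^2)$. So the total predictable variation and the jumps are $\prec(Nr(\tau)^3)^{-1}\prec\zeta^3$. By Bernstein's inequality for martingales, the stopped martingale stays below $\zeta$ in absolute value w.o.p. The same inequality for independent variables gives $|\langle\mu_0-f_0,\psi_0\rangle|\le\zeta$ w.o.p.

**Step 3: conditional averaging.** Let $s\ge\tau$, and work on the event $\{s-\tau<T_*\}$. Let $\bar Z=(\bar z_j)$ be the configuration at time $s$ obtained by switching off the forces on $[s-\tau,s]$ and keeping the noise.

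Given the past $\mathcal F_{s-\tau}$, the $\bar z_j$ are independent, their velocities are fixed, and the mean of their laws is $g_s$. By Section 2.2, Chernoff's bound and a union bound, $\bar Z$ is $K^2$-tame with overwhelming conditional probability.

If $s\le T_*$, the bound on the forces gives

$$|v_j(s)-\bar v_j|\prec\tau/\lambda=\varepsilon^{1/3},\qquad|x_j(s)-\bar x_j|\prec\tau^2/\lambda=\varepsilon^{7/6}. \tag{11}$$

Then $\bar Z$ is $K^2$-tame, and such displacements change $M$ and $W$ by bounded factors only. In $X_i$, a position derivative costs at most $\varepsilon^{-1}$ and a velocity derivative at most $\varepsilon^{-1/4}$, in the sense of $\prec$. Therefore

$$X_i(Z(s))-X_i(\bar Z)\prec\zeta\Lambda W(z_i(s)). \tag{12}$$

We claim that

$$\mathbb E\big[X_i(\bar Z)\mid\mathcal F_{s-\tau},\bar z_i\big]=(\mathcal D+\mathcal A[g_s])\psi(\bar z_i)+O_\prec\big(\zeta\Lambda W(\bar z_i)\big). \tag{13}$$

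Let $\rho_j$ be the conditional density of $\bar x_j$. It is a translate of $\nu_\tau$; let $\tilde\rho_j$ be the same translate of $P_{r(\tau)}$. Then $\rho_j\lesssim\tilde\rho_j$ and $\varepsilon|\nabla\rho_j|\prec\zeta\tilde\rho_j$. By (6) at time $s-\tau$, uniformly in $(x,v)$,

$$\varepsilon^3\sum_j\tilde\rho_j(x)\prec1,\qquad\sum_j\int M(x-x',v-\bar v_j)\,\tilde\rho_j(x')\,dx'\prec1. \tag{14}$$

Expand $E_i$ and $E_j$ as sums over an index $l$. Apart from $\mathcal D\psi$, there are three kinds of terms.

*Terms with $i,j,l$ distinct.* Integrate first over $\bar x_l$. Since $\int F_\varepsilon=0$, we have $\sum_l|F_\varepsilon*\rho_l|\prec\zeta$ uniformly. The sum over $j$ is then controlled by (14). These terms belong to the error in (13).

*The term $\Gamma_i$ in case (B).* Integrate by parts, moving $\varepsilon\nabla_x$ onto $\rho_j$. This gains a factor $\zeta$, and (14) applies again.

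*Terms involving only $i$ and $j$.* Since $F$ is odd, their sum is

$$\sum_{j\ne i}\Big[(F_\varepsilon\otimes u)(\bar z_i-\bar z_j):\nabla_v^2\psi+2\big((F_\varepsilon\cdot\nabla_w)u\big)(\bar z_i-\bar z_j)\cdot\nabla_v\psi\Big].$$

On the support of $F_\varepsilon$ we may replace $\rho_j(\bar x_j)$ by $\rho_j(\bar x_i)$, with error $\prec\zeta\tilde\rho_j(\bar x_i)$. Recall that $g_s(x,dv)=\varepsilon^3\sum_j\rho_j(x)\delta_{\bar v_j}(dv)$. By (9), the expectation of the sum is thus $\mathcal A[g_s]\psi(\bar z_i)$, up to the allowed error. The missing term $j=i$ has weight $\varepsilon^3\rho_i\prec\zeta^3$. This proves (13).

**Step 4: averaging in time.** Let $\Xi_s$ be $N^{-1}\sum_iX_i(\bar Z)$, multiplied by the indicator that $s-\tau<T_*$ and $\bar Z$ is $K^2$-tame. Then $\Xi_s\prec\Lambda$. The tameness indicator changes conditional expectations negligibly, since $X_i$ is always polynomially bounded in $1/\varepsilon$.

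The variables $\Xi_s'=\Xi_s-\mathbb E[\Xi_s\mid\mathcal F_{s-\tau}]$ are martingale differences along each progression $s_0+\tau\mathbb N$. Apply Burkholder's inequality and integrate over $s_0\in[0,\tau)$. For every $q<\infty$,

$$\Big\|\sup_{t'}\Big|\int_\tau^{t'}\Xi_s'\,ds\Big|\Big\|_{L^q(\mathbb P)}\prec\Big(\tau\int\Lambda^2\Big)^{1/2}\prec\varepsilon^{1/6},$$

with an exponent of $\eta$ independent of $q$. So this supremum is at most $\zeta$ w.o.p. The times $s<\tau$ contribute $\prec\tau\varepsilon^{-1/2}$. Combining this with Steps 1 and 2, (12) and (13) gives (10). ∎

**Uniformity.** We apply Proposition 4 to families $\psi^{t,y,\varphi}$ that are linear in a function $\varphi(v)$ supported in $\{|v|\lesssim K\}$. They are admissible when $\|\varphi\|_{C^3}\le1$, and Lipschitz in $(t,y)$ with constant $\varepsilon^{-C}$.

Expand $\varphi$ in a Fourier series times a cutoff. Take a union bound over the frequencies up to $1/\varepsilon$ and over a net of $(t,y)$ of polynomial size. Higher frequencies are negligible by (6). It follows that w.o.p. (10) holds simultaneously for all $t,y,\varphi$, with error $O_\prec(\zeta\|\varphi\|_{C^{10}})$.

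The next two sections prove the following statement.

**Proposition 5.** *W.o.p., for all $t\le T_*$:*

1. $\sup_x\|g_t(x)-f_t^\eta(x)\|_{-1}\le\varepsilon^{1/1000}$;
2. $\mu_t\{|x+\sigma v-y|\le r(\sigma)\}\lesssim r(\sigma)^3$ *for all $y$ and $\tau\le\sigma\le1$.*

## 4. Proof of Proposition 5 for Cauchy noise

The functions $\psi_s=P_{\eta\sigma}(x+\sigma v-y)\varphi(v)$ are admissible, and $\mathcal D\psi=0$. Define

$$\tilde g_t=S_tf_0+\int_0^tS_{t-s}Q_\eta(g_s,g_s)\,ds,\qquad\mathcal R=g-\tilde g .$$

The integrand is supported in $|v|\le K$. By (6), it is $\prec1$ in $\sup_x\|\cdot\|_{-2}$.

Apply (10) with $t'=t-\tau$. Since $H^{12}\subset C_b^{10}$ and the velocity tails of $S_tf_0$ are negligible,

$$\sup_{t\le T_*}\sup_x\|\langle v\rangle\mathcal R_t(x)\|_{H^{-12}}\prec\zeta .$$

For $t<\tau$ we have used $g_t=g_\tau$.

Set $J=(1-(\eta/7)^2\Delta_v)^7$ and $|h|_*=\|J^{-1}\langle v\rangle h\|_{L_v^2}$. Up to factors $\prec1$, this is the $H^{-14}$ norm of $\langle v\rangle h$. The difference $e=\tilde g-f^\eta$ vanishes at time zero and solves

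$$(\partial_t+v\cdot\nabla_x-\mathcal N)e=Q_\eta(g,e)+Q_\eta(e,f^\eta)+\mathcal E,$$

where $\mathcal E=Q_\eta(g,\mathcal R)+Q_\eta(\mathcal R,f^\eta)-\operatorname{Res}(f^\eta)$.

Suppose that, for some $t_1\le T_*$,

$$\sup_x|e_t(x)|_*\le\zeta^{1/5}\qquad\text{on }[0,t_1]. \tag{15}$$

We estimate $w=J^{-1}\langle v\rangle e$ in $L^2_{x,v}$. This is legitimate because $e$ is smooth in $x$ with values in every polynomially weighted $H_v^{-4}$.

*Transport.* In Fourier variables $(k,\xi)$, conjugating $v\cdot\nabla_x$ by $J$ adds a multiplier of modulus $|k\cdot\nabla_\xi\log J(\xi)|\le\eta|k|$. The noise absorbs it.

*Diffusion.* We have $a_\eta*g\ge0$. The $v$-derivatives of $a_\eta*(g-f^\eta)$ up to any fixed order are $\prec|e+\mathcal R|_*$. By (15), the coefficients of $Q_\eta(g,\cdot)$ are therefore $O(1)$ in $C_v^{80}$. Lemma 1 applies for each $x$.

*The nonlocal term.* We claim that $|Q_\eta(e,f^\eta)|_*\lesssim|e|_*$. Write

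$$e=\langle v\rangle^{-1}Jw=\sum_{|\alpha|\le14}(\eta\partial_v)^\alpha(c_\alpha w),\qquad|c_\alpha|\lesssim\langle v\rangle^{-1}.$$

Both $\|a_\eta*(c_\alpha w)\|_\infty$ and $\|\pi_\eta*(c_\alpha w)\|_2$ are $\lesssim\|w\|_2$. By Leibniz's rule, $\langle v\rangle Q_\eta(e,f^\eta)$ is a sum of terms $(\eta\partial_v)^\alpha h_\alpha$ with $|\alpha|\le14$ and $\|h_\alpha\|_2\lesssim\|w\|_2$. This proves the claim.

The same bound applies with $\mathcal R$ in place of $e$, so $\sup_x|\mathcal E|_*\prec\zeta$. Gronwall's lemma, with a rate $O(1)$, gives $\|w_t\|_{L^2_{x,v}}\prec\zeta$ on $[0,t_1]$.

Now let $t\le t_1$ and $t+\sigma\le T_*$. By Duhamel's formula for $\tilde g$ and $f^\eta$, we have $\sup_x|e_{t+\sigma}-S_\sigma e_t|_*\prec\sigma$. The kernel $P_{\eta\sigma}(x+\sigma v)$ and its $v$-derivatives are $\prec\sigma^{-3}$. Hence

$$\sup_x|e_{t+\sigma}|_*\prec\sigma+\sigma^{-3}\|w_t\|_{L^2_{x,v}} .$$

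Since $w_0=0$, this proves (15) up to time $\zeta^{1/4}\wedge T_*$. Taking $\sigma=\zeta^{1/4}$, it extends (15) from $t_1$ to $(t_1+\zeta^{1/4})\wedge T_*$. So (15) holds on $[0,T_*]$. Part 1 follows from (3) with $m=14$, since $\zeta^{1/70}=\varepsilon^{1/840}$.

For part 2, use (10) with terminal time $t+\sigma$, with $t'=t$ and with $\varphi=\chi$:

$$\langle\mu_t,P_{\eta\sigma}(x+\sigma v-y)\rangle=\langle f_t^\eta+e_t,\,P_{\eta\sigma}(x+\sigma v-y)\chi\rangle+O_\prec(\zeta).$$

On the support of $\chi$, the $v$-derivatives of this test function are $\prec P_{\eta\sigma}(x-y)$. So $e_t$ contributes $O_\prec(\zeta^{1/5})$, while $f^\eta_t$ contributes $O(1)$. ∎

## 5. Proof of Proposition 5 for Brownian noise

### 5.1 The linear Landau diffusion

We have $a*f\ge c\langle v\rangle^{-3}I$. Indeed, $\xi\cdot a(w)\xi=A|w\times\xi|^2|w|^{-3}$. A fixed positive amount of the mass of $f(t,x,\cdot)$ lies in a fixed ball and outside any cylinder of small fixed radius.

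Define

$$\mathcal B_s=\mathcal A[f^\eta_{s\wedge T}]+(1-\chi)\Delta_v .$$

Its coefficients are $O(1)$ in every $C_b^m$. Since $a_\eta*f^\eta=a*f+O(\eta)$, its diffusion matrix is at least $c\eta^{3/4}I$.

Let $\mathsf p(s,x,v;t,y,w)$ be the transition density of the diffusion with generator $v\cdot\nabla_x+\mathcal N+\mathcal B_s$. Let $\mathcal U(t,s)$ be the associated forward propagator. By the usual $L^p$ energy estimate and the maximum principle, $\mathcal U$ is $O(1)$ in the norms $\|\langle v\rangle^4\cdot\|_{L^p}$, $2\le p\le\infty$.

Our test functions are

$$\psi_s(x,v)=\int\mathsf p(s,x,v;t,y,w)\,\varphi(w)\,dw,$$

with $\varphi$ supported in $\{|w|\lesssim K\}$. They satisfy $\mathcal D\psi=-\mathcal B\psi$. Put $\hat r=r(\sigma)-\varepsilon$, so that $\hat r\asymp r$ for $\sigma\ge\tau$.

**Lemma 6.** *There is an absolute constant $C_0$ such that the following hold.*

*For $0<\sigma\le\eta^{C_0}$, the density $\mathsf p$ is the periodization in $y$ of*

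$$\hat r^{-3}\sigma^{-3/2}\,\mathsf q_{s,t}\Big(x,v;\frac{y-x-\sigma v}{\hat r},\frac{w-v}{\sqrt\sigma}\Big).$$

*The function $\mathsf q_{s,t}(x,v;\xi,\xi')$ and each of its derivatives in these four variables are $\prec\langle\xi\rangle^{-4}\langle\xi'\rangle^{-4}$.*

*For $\eta^{C_0}\le\sigma\le T+2$, the function $\psi_s$ and each of its derivatives in $(x,v)$ are $\prec\|\varphi\|_\infty$.*

*Proof.* Lift the diffusion to $\mathbb R^6$:

$$dX=V\,dt+\sqrt{2\eta\varepsilon}\,dB,\qquad dV=\mathbf b\,dt+\Sigma\,dB'.$$

Here $\Sigma$ is the square root of twice the diffusion matrix, and each derivative of $\Sigma$ is $\prec1$. For large $C_0$ we have $\sigma\|\nabla\Sigma\|_\infty^2\le1$. So the Gronwall factors in the variational equations are $O(1)$.

The function $\mathsf q$ is the density of

$$\Theta=\big((X_t-x-\sigma v)/\hat r,\ (V_t-v)/\sqrt\sigma\big).$$

Apply Burkholder's inequality to the variational equations. It shows that $\Theta$ and its derivatives in $(x,v)$ have all Malliavin–Sobolev norms $\prec1$. It also shows that the Malliavin derivatives of $\Theta$ at time $s'$, with respect to $B$ and $B'$, are

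$$\big(\sqrt{2\eta\varepsilon}\,I/\hat r,\ 0\big)\qquad\text{and}\qquad\big((t-s')\Sigma_{s'}/\hat r,\ \Sigma_{s'}/\sqrt\sigma\big),$$

up to errors $\prec\sqrt\sigma$ in $L^q(\mathbb P;L^2(ds'))$. The exponents of $\eta$ here do not depend on $q$.

The Gram matrix of the displayed terms is at least $c\eta^{3/4}I$, because $\hat r^2\asymp\eta\varepsilon\sigma+\sigma^3$. For large $C_0$, the Malliavin matrix is therefore at least $\eta I$ outside an event of probability $O(\sigma^q)$, for every $q$. Ellipticity bounds the $L^q$ norms of its inverse by $C_q(\eta\varepsilon\sigma)^{-1}$. Since $\sigma\le\varepsilon^{\gamma C_0}$, the exceptional event is negligible. So the inverse has all $L^q$ norms $\prec1$.

Malliavin's integration by parts formula [20, Propositions 2.1.4 and 2.1.5] bounds each Schwartz seminorm of the density by a polynomial in finitely many of these norms. The same formula, applied to $\partial\,\mathbb EG(\Theta)=\mathbb E[\nabla G(\Theta)\cdot\partial\Theta]$ and its iterates, handles derivatives in $(x,v)$. This proves the first statement.

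At $\sigma=\eta^{C_0}$ it gives $\|\psi_s\|_{H^{2n}}\prec\|\varphi\|_\infty$. By Lemma 1, the backward equation propagates this bound to earlier times with an $O(1)$ factor. ∎

For $\sigma\le\eta^{C_0}$, the lemma shows that $\psi_s$ is the periodization of

$$\hat r^{-3}\int\mathsf q\Big(x,v;\frac{y-x-\sigma v}{\hat r},\xi'\Big)\varphi(v+\sqrt\sigma\,\xi')\,d\xi'. \tag{16}$$

For larger $\sigma$ we have $1\prec W$. Hence $\psi$ is admissible when $\|\varphi\|_{C^3}\le1$. Differentiating $\mathsf p$ directly instead gives, for $\sigma\ge\tau$,

$$|\nabla_v^d\psi_s|\prec\sigma^{-d/2}W_s\,\|\varphi\|_\infty. \tag{17}$$

### 5.2 The equation for the error

In this section, put

$$e=g-f^\eta,\qquad n(s,x)=\|e_s(x)\|_{-1},\qquad\delta=\varepsilon^{1/200}.$$

The coefficients of $\mathcal A[e_s]$ and their first $v$-derivatives are $\prec n(s,x)$.

By Lemma 2 and the rapid decay of $f^\eta$, the quantity $\langle f_s^\eta,\psi_s\rangle$ is constant in $s\le t\wedge T$, up to $O_\prec(\varepsilon\|\varphi\|_\infty)$. Since $\chi=1$ on the support of $g_s$, (10) becomes

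$$\langle\mu_{t'}-f_{t'}^\eta,\psi_{t'}\rangle=\int_0^{t'}\langle g_s,\mathcal A[e_s]\psi_s\rangle\,ds+O_\prec(\zeta\|\varphi\|_{C^{10}}). \tag{18}$$

We will choose a large absolute exponent $p$, and then $\theta=\eta^{C_1}$ with $C_1\ge C_0$ large. The exponents hidden in $\prec$ do not depend on $p$ or $C_1$.

**Non-concentration.** Suppose $n\le\delta$ on $[0,t']$. Then the right side of (18) is $\prec\delta\|\varphi\|_{C^{10}}$.

The coefficients of $\mathcal B$ are $O(1)$. So for $\tau\le\sigma\le1$, with probability at least $1/2$, the diffusion started at $(x,v)$ ends within $Cr(\sigma)$ of $x+\sigma v$ and within $C\sqrt\sigma$ of $v$. Also $\langle f_{t'}^\eta,\psi_{t'}\rangle\lesssim\int|\varphi|\langle w\rangle^{-4}dw$.

Take the terminal time $t'+\sigma$ in (18), and integrate over the terminal position in a ball of radius $Cr(\sigma)$. The choice $\varphi=\chi$ gives part 2 of Proposition 5 at time $t'$. A bump function of radius $C\theta$ gives

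$$\mu_{t'}\{|x+\sigma v-y|\le r(\sigma),\ |v-w|\le\theta\}\lesssim r(\sigma)^3\theta^3\qquad(\tau\le\sigma\lesssim\theta^2).$$

It remains to prove that $n\le\delta$ on $[0,T_*]$. We use induction in steps of length $\tau$. Fix $t_1\le T_*$ and assume $n\le\delta$ on $[0,t_1-\tau]$. The last estimate, with lag $\sigma+\tau$, gives

$$\langle g_s,\,P_{r(\sigma)}(x+\sigma v-y)\,P_\theta(v-w)\rangle\lesssim1\qquad(s\le t_1-\tau,\ \ \tau\le\sigma\lesssim\theta^2). \tag{19}$$

**Decomposition.** Take $t'=t-\tau$ in (18). Compare the diffusion with the free semigroup on $[t-\tau,t]$ by Duhamel's formula. By (16) and (6),

$$\langle\mu_{t-\tau},\psi_{t-\tau}\rangle-\langle g_t(y),\varphi\rangle\prec\|\varphi\|_{C^2}\int_0^\tau(1+\sigma/\varepsilon)\,d\sigma\prec\zeta\|\varphi\|_{C^2}.$$

So the left side of (18) may be replaced by $\langle e_t(y),\varphi\rangle$.

Let $\omega_0+\omega_1+\omega_2=1$ be a smooth partition of unity in $\sigma=t-s$, subordinate to $\{\sigma<2\tau\}$, $\{\tau<\sigma<2\theta^2\}$ and $\{\sigma>\theta^2\}$. Define

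$$\begin{aligned}e_t^1&=\int_0^t\omega_2\,\mathcal U(t,s)Q_\eta(e_s,f_s^\eta)\,ds,\\e_t^2&=\int_0^t\omega_2\,\mathcal U(t,s)Q_\eta(e_s,e_s)\,ds,\\e_t^3&=\int_0^t\omega_1\,\mathcal U(t,s)Q_\eta(e_s,g_s)\,ds,\end{aligned}$$

and $\mathcal R=e-\chi(e^1+e^2+e^3)$. These integrals involve only times $s\le t-\tau$.

The part of (18) carrying $\omega_0$ is $\prec\tau\varepsilon^{-1/2}\|\varphi\|_{C^2}$, and $(1-\chi)e$ is negligible. Hence $\|\mathcal R\|_{-10}\prec\zeta$; for $t<\tau$ we again use $g_t=g_\tau$. By (17), $\|\mathcal R\|_0\prec1$. So (3) gives, uniformly for $t\le t_1$ and all $y$,

$$\|\mathcal R_t(y)\|_{-1}\prec\varepsilon^{1/120}. \tag{20}$$

This settles the case $t_1\le\tau$.

Next, $|\langle e_s,\mathcal A[e_s]\psi_s\rangle|\le\int n\,\|\mathcal A[e_s]\psi_s\|_{C_v^1}\,dx$. The induction hypothesis and (17) give

$$\|\chi e_t^2(y)\|_{-1}\prec\theta^{-C}\delta^2. \tag{21}$$

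### 5.3 The contraction

A direct estimate of $e^3$ gives only $O_\prec(\delta)$, which does not close the induction. We gain a power of $\theta$ by passing to $L^p$. Let $\|\cdot\|_p$ denote the norm of $L^p([0,t_1]\times\mathbb T^3)$.

**Lemma 7.** *We have* $\big\|\,\|\chi e^3\|_{-1}\big\|_p\prec\theta^{1/(20p)}\|n\|_p$.

*Proof.* Write $\mathcal A[e_s]=n(s,x)\,\mathcal C_s$, where $\mathcal C_s$ is a second-order operator in $v$ with coefficients $\prec1$. Freeze $\mathcal C$ and $g$, and restrict all $s$-integrals to $[0,t_1-\tau]$. Then $e^3$ is a linear function of $n$, defined for all $t\in\mathbb R$.

Split $\omega_1$ into $O(\log(1/\varepsilon))$ smooth dyadic pieces. It suffices to treat one piece $\omega$, supported where $t-s\asymp\sigma$. Let $r=r(\sigma)$. The contribution of this piece is

$$G(t,y,w)=\int\omega(t-s)\,\langle g_s,\,n\,\mathcal C_s\mathsf p(s,\cdot\,;t,y,w)\rangle\,ds .$$

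Lemma 6 and the forward equation $(\partial_t+w\cdot\nabla_y)\mathsf p=(\eta\varepsilon\Delta_y+\mathcal B_t^*)\mathsf p$ give

$$|G|+r|\nabla_yG|+\sigma|(\partial_t+w\cdot\nabla_y)G|\prec H[|n|], \tag{22}$$

where

$$H[n]=\frac1\sigma\int_{t-s\asymp\sigma}\big\langle g_s,\,n\,P_r(x+(t-s)v-y)\,P_{\sqrt\sigma}(w-v)\big\rangle\,ds .$$

The map $n\mapsto\int H[n]\,dw$ has norm $\prec1$ on $L^\infty$, by (6). It has norm $\prec1$ on $L^1$, because $\sup_x\|g_s(x)\|_0\prec1$. Hence

$$\big\|\,\|G\|_0\big\|_p\prec\|n\|_p. \tag{23}$$

Now let $\varphi=\chi(w)e^{i\xi\cdot w}$ and $I(t,y)=\int G\varphi\,dw$. We claim that

$$\|I\|_2\prec\langle\xi\rangle^2\theta^{1/4}\|n\|_2. \tag{24}$$

Put $r'=\theta^{-1/2}r$, and split $I$ into $P_{r'}*_yI$ and $I-P_{r'}*_yI$.

*Low frequencies.* In (16), a $v$-derivative either costs a factor $\prec1$ or acts as $-\sigma\nabla_y$. In the second case, move it onto $P_{r'}$. For $d\le2$ this gives

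$$|\nabla_v^d(P_{r'}*_y\psi_s)|\prec\langle\xi\rangle^2(1+\sigma/r')^2P_{r'}(x+(t-s)v-y).$$

The $L^1$ and $L^\infty$ bounds used above now give $\|P_{r'}*_yI\|_2\prec\langle\xi\rangle^2\sigma(1+\sigma/r')^2\|n\|_2$. Since $r^2\ge\sigma^3$, we have $\sigma(1+\sigma/r')^2\lesssim\theta$.

*High frequencies.* Cover the support of $\chi$ by a grid of cubes of side $\theta$, with centres $w_\alpha$. Let $I_\alpha$ and $H_\alpha$ be the integrals of $G\varphi$ and $H$ over the cube $\alpha$. Since $\tau\lesssim\sigma\lesssim\theta^2$, we have $r/\sigma\lesssim\theta$. So (22) gives

$$|I_\alpha|+\frac r\theta\,|(\partial_t+w_\alpha\cdot\nabla_y)I_\alpha|\prec H_\alpha[|n|].$$

The integral of $P_{\sqrt\sigma}(w-v)$ over the cube is $\lesssim\theta^3P_\theta(v-w_\alpha)$. By (19), $H_\alpha[1]\lesssim\theta^3$. The Cauchy–Schwarz inequality and the $L^1$ bound then give

$$\sum_\alpha\|H_\alpha[|n|]\|^2_{L^2(\mathbb R\times\mathbb T^3)}\lesssim\theta^3\sum_\alpha\|H_\alpha[n^2]\|_{L^1(\mathbb R\times\mathbb T^3)}\prec\theta^3\|n\|_2^2 .$$

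Let $(\varpi,k)$ be the Fourier variables dual to $(t,y)$, and set $m_\alpha=1+(r/\theta)^2(\varpi+k\cdot w_\alpha)^2$. We have shown that $\sum_\alpha\|m_\alpha^{1/2}\hat I_\alpha\|_{L^2}^2\prec\theta^3\|n\|_2^2$.

For $k\ne0$, sum first along the coordinate direction in which $k$ is largest. This gives

$$\sum_\alpha m_\alpha^{-1}\prec\theta^{-2}\Big(1+\frac1{r|k|}\Big).$$

Therefore, by the Cauchy–Schwarz inequality,

$$(1-e^{-r'|k|})^2\Big|\sum_\alpha\hat I_\alpha\Big|^2\prec\theta^{-2}\Big(1+\frac{r'}r\Big)\sum_\alpha m_\alpha|\hat I_\alpha|^2 .$$

Plancherel's theorem gives $\|I-P_{r'}*_yI\|_2^2\prec\theta^{1/2}\|n\|_2^2$. This proves (24).

Interpolating (24) with the $L^\infty$ bound gives $\|I\|_p\prec\langle\xi\rangle^2\theta^{1/(2p)}\|n\|_p$. Expanding test functions in Fourier series, we obtain

$$\big\|\,\|\chi G\|_{-10}\big\|_p\prec\theta^{1/(2p)}\|n\|_p .$$

The lemma follows from this, (23), (3) and Hölder's inequality. ∎

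### 5.4 Closing the induction

Write $e=\chi e^1+e'$ and $n'=\|e'\|_{-1}$, and let $Y(t)=\|\langle v\rangle^4e_t^1\|_{L^p_{x,v}}$. For each $x$ we have the two bounds

$$\|\langle v\rangle^4Q_\eta(h,f^\eta)\|_{L_v^p}\lesssim\|\langle v\rangle^4h\|_{L_v^p},\qquad\|\langle v\rangle^4Q_\eta(h,f^\eta)\|_{L_v^p}\prec\|h\|_{-1}.$$

The first uses $|a_\eta|\lesssim|w|^{-1}$ and $\|\pi_\eta\|_1=1$. The second uses $\|a_\eta\|_{C^3}\prec1$.

Apply the first bound to $\chi e^1$ and the second to $e'$. This gives

$$Y(t)\le C\int_0^tY(s)\,ds+O_\prec(\|n'\|_p),$$

with $C$ independent of $\varepsilon$. By Gronwall's lemma, $\|n\|_p\prec\|n'\|_p$. Now (20), (21) and Lemma 7 yield

$$\|n\|_p\prec\varepsilon^{1/120}+\theta^{-C}\delta^2+\theta^{1/(20p)}\|n\|_p .$$

Given $p$, choose $C_1$ so large that the last term is absorbed. For small $\gamma_0$ we obtain $\|n\|_p\le\varepsilon^{1/150}$.

W.o.p. all particle paths on $[0,T_*]$ are $\frac13$-Hölder with constant $\varepsilon^{-1}$. So $n$ is $\frac13$-Hölder in $(t,x)$ with constant $\varepsilon^{-C}$. If $n>\delta$ at some point of $[0,t_1]\times\mathbb T^3$, then, since $t_1\ge\tau$, we would have $\|n\|_p\ge\varepsilon^{C'/p}\delta/2$ with $C'$ absolute. This is a contradiction when $p$ is a large absolute constant.

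The induction is complete, and Proposition 5 follows. ∎

## 6. Proof of the Theorem

We first show that $T_*=T$ w.o.p.

**Velocities.** Apply Steps 1 and 3 of the proof of Proposition 4 to a single particle, with $\psi=\langle v\rangle^q$. They hold with $W=\psi$, $\beta=\Lambda=1$ and $\mathcal D\psi=\Gamma_i=0$. The exponents of $\eta$ do not depend on $q$.

By Proposition 5(1), w.o.p. $|\mathcal A[g_s]\psi|\lesssim\psi$ for all $s\le T_*$. Let $m(t)=\mathbb E\,\psi(v_i(t\wedge T_*))$. Dynkin's formula for $\Psi_i=(1+O_\prec(\lambda))\psi(v_i)$, followed by (12) and (13), gives

$$m(t)\lesssim1+\int_0^tm(s)\,ds+O_\prec(\tau)\,m(t).$$

The last term accounts for the times $T_*<s<T_*+\tau$. These enter when the condition $s\le T_*$ is replaced by the $\mathcal F_{s-\tau}$-measurable condition $s-\tau<T_*$.

Hence $m(T)\lesssim1$ for every $q$. By Markov's inequality, w.o.p. $|v_i(T_*)|\le K/2$ for all $i$.

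**Densities.** For $\sigma\ge\tau$, Proposition 5(2) gives (5) with a constant in place of $K$.

Let $\sigma<\tau$, and fix a deterministic time $t\ge\tau$. Consider the $\mathcal F_{t-\tau}$-measurable event that the bound of Proposition 5(2) holds at time $t-\tau$. On this event, use that bound with lag $\sigma+\tau$. It shows that the number of $j$ with

$$|\bar x_j+\sigma\bar v_j-y|\le10\,r(\sigma)$$

has conditional mean $\lesssim Nr(\sigma)^3$. Since $Nr(\sigma)^3\ge1$, Chernoff's bound shows that this number is at most $\sqrt K\,Nr(\sigma)^3$ w.o.p. For $t<\tau$ the same holds if we switch off the forces on $[0,t]$, because the free particles are independent with law $S_tf_0$.

Take a union bound over a net of $(t,\sigma,y)$ of mesh $\varepsilon^5$. In one time interval of the net, a given noise oscillates by more than $\varepsilon$ with probability $O(\varepsilon^4)$. So w.o.p. at most $\sqrt K$ noises do so in any such interval. Together with (11), this gives

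$$\mu_t\{|x+\sigma v-y|\le2r(\sigma)\}\lesssim\sqrt K\,r(\sigma)^3$$

for all $t\le T_*$, $\sigma\le1$ and $y$.

Thus w.o.p. both conditions of tameness hold at time $T_*$ with room to spare. By right continuity, the configuration stays tame for a short time after $T_*$. This forces $T_*=T$.

**Convergence.** During a time $\tau$, velocities change by $O_\prec(\varepsilon^{1/3})$. A noise oscillates by more than $\varepsilon^{1/2}$ during a time $2\tau$ with probability $O(\varepsilon^{1/3})$. By Chernoff's bound, w.o.p. both $\mu_t$ and $g_t$ are within $\varepsilon^{1/4}$ of $\mu_{(t-\tau)_+}$ in $d_{\rm BL}$, for all $t\le T$. Proposition 5(1) and Lemma 2 then give, w.o.p.,

$$\sup_{t\le T}d_{\rm BL}(\mu_t,f_t)\lesssim\varepsilon^{1/4}+\varepsilon^{1/1000}+\eta\lesssim\eta .$$

By exchangeability, the $j$-particle marginal differs from $\mathbb E\,\mu_t^{\otimes j}$ by $O(j^2/N)$ in total variation. This gives the last assertion of the Theorem. ∎
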